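\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Dirichlet's theorem with two denominators]{Dirichlet's theorem with a product of two denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We answer a question of Bourgain on improving Dirichlet's theorem by means of a product of two denominators. For a real number $\alpha$, let
\begin{equation*}
    f_\alpha(Q)=Q\min_{1\leq m,n\leq Q}\norm{mn\alpha}.
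\end{equation*}
Einsiedler and Lindenstrauss showed that $f_\alpha(Q)$ tends to zero along almost all scales, and observed that it need not tend to zero. We prove that, as $Q\to\infty$ and uniformly in $\alpha$,
\begin{equation*}
    f_\alpha(Q)=\sup_{a/D}\left(\frac{Q}{D}-Q^3\abs{\alpha-\frac{a}{D}}\right)^{+}+o(1),
\end{equation*}
where $a/D$ runs over the reduced fractions such that $D$ has a prime factor larger than $Q$. Consequently, an irrational $\alpha$ satisfies $f_\alpha(Q)\to0$ if and only if $p^2\norm{kp\alpha}\to\infty$ along the primes for every $k\geq1$. We obtain the corresponding formula for simultaneous approximation in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

For $\alpha\in\R^d$, we write $|\alpha|$ for the supremum norm and $\norm{\alpha}$ for the distance to $\Z^d$. The letter $p$ always denotes a prime, $\N=\{1,2,\dots\}$ and $t^+=\max\{t,0\}$. By Dirichlet's theorem, for every real $Q\geq1$ there is an integer $1\leq q\leq Q$ with $\norm{q\alpha}\leq Q^{-1/d}$. When $\alpha$ is badly approximable, this is sharp up to a constant. Allowing $q$ to be a product of two integers leads to the function
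\begin{equation*}
    f_\alpha(Q):=Q^{1/d}\min_{1\leq m,n\leq Q}\norm{mn\alpha}\leq 1.
\end{equation*}

For $d=1$, Bourgain asked whether the second factor improves Dirichlet's theorem, that is, how $f_\alpha(Q)$ behaves for an arbitrary $\alpha$. The question is recorded in \cite[Section 1.4]{EL}. For almost every $\alpha$ and for square roots of rationals, Blomer, Bourgain, Radziwi\l\l\ and Rudnick \cite{BBRR} showed that $f_\alpha(Q)\ll_{\alpha,\eps}Q^{-1+\eps}$; see also \cite{Carmon}. For arbitrary $\alpha$, Einsiedler and Lindenstrauss \cite[Theorem 1.8]{EL} derived the following from their classification of invariant measures on adelic quotients of $\mathrm{SL}_2$.

\begin{theorem}[Einsiedler--Lindenstrauss]\label{thm:EL}
Given $\eps>0$ and $\ell\in\N$, there is $N$ such that for all $\alpha\in\R$ and $Q>10$ one can find positive integers $n\leq N$ and $q\leq Q$ with
\begin{equation*}
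    \norm{qn^{2\ell}\alpha}\leq\min\left\{\frac{\eps}{q},\frac{1+\eps}{Q}\right\}.
\end{equation*}
\end{theorem}

They deduce that $f_\alpha(e^t)\to0$ along almost all scales $t$, for every real $\alpha$. They also point out that some scales may have to be excluded: if $Q=p-1$ and $\alpha$ is within $\frac12Q^{-3}$ of a reduced fraction $a/p$, then $f_\alpha(Q)\gg1$. This leaves open which scales are exceptional, and which numbers satisfy $f_\alpha(Q)\to0$.

Their example has a natural general form. The \emph{denominator} of a point $\xi\in\Q^d$ is the least $D\in\N$ with $D\xi\in\Z^d$. The lattice $L_\xi:=\Z^d+\Z\xi$ then has covolume $1/D$. Define
\begin{equation*}
    f^*_\alpha(Q):=Q^{1/d}\,\sup_{\xi}\,\min\left\{\abs{\lambda+t(\alpha-\xi)}:\lambda\in L_\xi\setminus\{0\},\ t\in[-Q^2,Q^2]\right\},
\end{equation*}
where $\xi$ runs over the rational points whose denominator has a prime factor larger than $Q$. For such a point, and for $m,n\leq Q$ and $\ba\in\Z^d$, the vector $\lambda=mn\xi-\ba$ is nonzero, and $mn\alpha-\ba=\lambda+mn(\alpha-\xi)$. Hence
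\begin{equation}\label{eq:trivial}
    f_\alpha(Q)\geq f^*_\alpha(Q).
\end{equation}
When $d=1$ and $\xi=a/D$ we have $L_\xi=D^{-1}\Z$, so that
\begin{equation}\label{eq:dimension_one}
    f^*_\alpha(Q)=\sup_{a/D}\left(\frac{Q}{D}-Q^3\abs{\alpha-\frac aD}\right)^+.
\end{equation}

We prove that there is no other obstruction, at any large scale and in any dimension.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and $0<\eps<1$. There is $Q_0=Q_0(d,\eps)$ such that, for all $Q\geq Q_0$ and all $\alpha\in\R^d$,
\begin{equation*}
    f^*_\alpha(Q)\leq f_\alpha(Q)\leq f^*_\alpha(Q)+\eps.
\end{equation*}
If in addition $f_\alpha(Q)\geq\eps$, then there is $\xi\in\Q^d$ of denominator $kp$, with $k\in\N$ and $p$ prime, such that
\begin{equation*}
    Q<p\leq kp<AQ\qquad\text{and}\qquad\abs{\alpha-\xi}<AQ^{-2-1/d},
\end{equation*}
where $A=(2/\eps)^d$.
\end{theorem}

In dimension one this identifies exactly the numbers for which the second factor improves Dirichlet's theorem by an arbitrarily large constant at all large scales.

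\begin{corollary}\label{cor:criterion}
An irrational number $\alpha$ satisfies $\lim_{Q\to\infty}f_\alpha(Q)=0$ if and only if
\begin{equation*}
    \lim_{p\to\infty}p^2\norm{kp\alpha}=\infty\qquad\text{for every }k\in\N.
\end{equation*}
For every $d\geq1$, a vector $\alpha\in\R^d$ with $\lim_{q\to\infty}q^{1+1/d}\norm{q\alpha}=\infty$ satisfies $\lim_{Q\to\infty}f_\alpha(Q)=0$.
\end{corollary}

Thus $f_\alpha(Q)\to0$ for every number of irrationality exponent less than $3$, for every badly approximable vector and, by Roth's theorem, for every vector with algebraic coordinates. We shall also see that the real numbers with $f_\alpha(Q)\not\to0$ form a set of Hausdorff dimension $2/3$.

As in \cite{EL}, we average over multiples $n\alpha$ and pass to a limit, but we do not classify invariant measures. Instead, Poisson summation and a sieve are applied to the average counting measure of the lattices attached to these multiples. The argument gives no rate of decay for $f_\alpha(Q)$. It also does not recover the bounded multipliers or the powers in Theorem~\ref{thm:EL}.

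The approximation properties of the multiples of a fixed number have been studied from several other angles. Einsiedler, Fishman and Shapira \cite{EFS} proved that $\inf_n\liminf_q q\norm{qn\alpha}=0$ for every real $\alpha$, using a theorem of Lindenstrauss \cite{Lindenstrauss}. Further results appear in \cite{BBEK,BFS}.

\section{Proof of Theorem \ref{thm:main}}

We use two known estimates. The first is a standard consequence of Weil's bound for Kloosterman sums (see \cite[Theorem 13]{Shparlinski}). If $\gcd(h,M)=1$ and $I,J$ are sets of at most $M$ consecutive integers, then the congruence $mn\equiv h\pmod M$ has
\begin{equation*}
    \frac{\varphi(M)}{M^2}\,\#I\,\#J+O(M^{1/2+o(1)})
\end{equation*}
solutions in $I\times J$. We only need the following special case.

\begin{lemma}\label{lem:hyperbola}
Let $M$ be sufficiently large and $\gcd(h,M)=1$. If $I,J$ are intervals of length at least $M^{4/5}$, then $mn\equiv h\pmod M$ for some integers $m\in I$ and $n\in J$.
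\end{lemma}

The second concerns the number $\Psi(x,z)$ of positive integers up to $x$ that are \emph{$z$-smooth}, meaning that they have no prime factor larger than $z$. Put $u=\log x/\log z$. Dickman's theorem \cite[Chapter III.5]{Tenenbaum} says that $\Psi(x,z)\sim\varrho(u)x$ as $x\to\infty$, uniformly for bounded $u$, where $\varrho$ is positive and continuous on $[0,\infty)$. Hildebrand and Tenenbaum \cite[Theorem 3]{HT} proved that there is an exponent $\beta=\beta(x,z)$ such that, uniformly for $x\geq z\geq2$ and $1\leq c\leq z$,
\begin{equation}\label{eq:HT}
    \Psi(cx,z)=c^{\beta}\,\Psi(x,z)\left(1+O\left(\frac1u+\frac{\log z}{z}\right)\right).
\end{equation}

\begin{lemma}\label{lem:smooth}
As $\min\{x,z\}\to\infty$, we have
\begin{equation*}
    \Psi(2x,z)^2=(1+o(1))\,\Psi(x,z)\,\Psi(4x,z).
\end{equation*}
\end{lemma}

\begin{proof}
Along a sequence on which $u$ is bounded, apply Dickman's theorem. Along a sequence on which $u\to\infty$, apply \eqref{eq:HT} with $c=2$ and $c=4$.
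\end{proof}

Set $\gamma=1/(100d)$. Most of the work goes into a rough form of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:main}
Let $0<\eps<1$ and let $Q$ be sufficiently large in terms of $d$ and $\eps$. If $\alpha\in\R^d$ satisfies $f_\alpha(Q)\geq\eps$, then there is $\xi\in\Q^d$ of denominator $D\leq Q^{1+\gamma}$ with $\abs{\alpha-\xi}\leq Q^{-9/5-1/d}$.
\end{proposition}

We first deduce the theorem and its corollary.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:trivial}, and since $f^*_\alpha(Q)\geq0$, we may assume that $f_\alpha(Q)\geq\eps$. Take $\xi$ and $D$ from Proposition~\ref{prop:main} and put $\theta=\alpha-\xi$.

We have $\norm{D\alpha}\leq D|\theta|<\eps Q^{-1/d}$, so $D$ is not a product of two integers in $[1,Q]$. Thus $D>Q$, and $D$ has no divisor in $[Q^\gamma,Q]$. If all prime factors of $D$ were less than $Q^\gamma$, multiplying them one at a time would produce a divisor in $[Q^\gamma,Q^{2\gamma}]$. Therefore $D=kp$ with $p>Q$ and $k<Q^\gamma$.

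Let $T$ be the largest number such that $T\leq Q^2$ and $T|\theta|\leq AQ^{-1/d}$. Then $T\geq Q^{9/5}$. We claim that
\begin{equation}\label{eq:claim}
    Q^{1/d}\abs{\lambda+t\theta}\geq f_\alpha(Q)-\frac{\eps}{4}\qquad\text{for all }\lambda\in L_\xi\setminus\{0\},\ |t|\leq T.
\end{equation}
To prove this we may assume that $t\geq0$ and that the left side is at most $1$. Then $|\lambda|\leq(1+A)Q^{-1/d}$, so $0<|k\lambda|<1$. Write $\lambda\equiv h\xi\pmod{\Z^d}$. Since $k\lambda\notin\Z^d$, the prime $p$ does not divide $h$. Hence $c=\gcd(h,D)$ divides $k$.

Put $\delta=\eps/(4A)$, and choose an interval $I\subset(0,\sqrt T]$ of length $\delta\sqrt T/2$ whose closure contains $\sqrt t$. The intervals $c^{-1}I$ and $I$ have length at least $\delta Q^{9/10-\gamma}/2\geq D^{4/5}$, and $D/c>Q$. Apply Lemma~\ref{lem:hyperbola} to these intervals and to the residue $h/c$ modulo $D/c$. We obtain integers $m,n\in I$ with $mn\equiv h\pmod D$. They satisfy $m,n\leq Q$ and $|mn-t|\leq\delta T$, whence
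\begin{equation*}
    \norm{mn\alpha}\leq\abs{\lambda+mn\theta}\leq\abs{\lambda+t\theta}+\delta AQ^{-1/d}.
\end{equation*}
This proves \eqref{eq:claim}.

Now let $\eta=\frac{\eps}{2}Q^{-1/d}$. By \eqref{eq:claim}, the symmetric convex body $[-\eta,\eta]^d+[-T,T]\theta$ contains no nonzero point of $L_\xi$. Its volume is at least $2^d\eta^{d-1}(\eta+T|\theta|)$, so Minkowski's theorem gives
\begin{equation*}
    \eta^{d-1}(\eta+T|\theta|)<\frac1D<\frac1Q.
\end{equation*}
It follows that $D<\eta^{-d}=AQ$ and that $T|\theta|<\eta^{1-d}/Q<AQ^{-1/d}$. The last inequality forces $T=Q^2$. Hence $|\theta|<AQ^{-2-1/d}$, and \eqref{eq:claim} shows that $f^*_\alpha(Q)\geq f_\alpha(Q)-\eps/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:criterion}]
Suppose that $f_\alpha(Q)\geq\eps$ for arbitrarily large $Q$. Theorem~\ref{thm:main} gives arbitrarily large integers $D=kp$, with $k<A$, such that
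\begin{equation*}
    \norm{D\alpha}\leq A^2Q^{-1-1/d}\leq A^4D^{-1-1/d}.
\end{equation*}
Some value of $k$ occurs infinitely often. This proves the second assertion and the ``if'' part of the first.

The converse is a variant of the example in \cite{EL}. Let $\alpha$ be irrational, and let $k\in\N$ and $C\geq1$. Suppose that for infinitely many $p$ there is an integer $a$ with $|kp\alpha-a|\leq Cp^{-2}$. For large $p$ we have $p\nmid a$, since otherwise $\norm{k\alpha}\leq Cp^{-3}$. So the denominator of $a/(kp)$ is a multiple of $p$ and is at most $kp$. With $Q=p/(2\sqrt C)$, formulas \eqref{eq:trivial} and \eqref{eq:dimension_one} give
\begin{equation*}
    f_\alpha(Q)\geq\frac{Q}{kp}-\frac{CQ^3}{kp^3}=\frac{3}{8k\sqrt C}.\qedhere
\end{equation*}
\end{proof}

It remains to prove Proposition~\ref{prop:main}. Fix $\eps$, and fix a sequence of pairs $(\alpha,Q)$ with $Q\to\infty$ and $f_\alpha(Q)\geq\eps$. It is enough to show that the conclusion of the proposition holds for some term of every such sequence, so we may pass to subsequences freely. We omit the index of the sequence and always take $Q$ large. Implied constants may depend on $d$ and $\eps$.

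For $n\in\N$ consider the unimodular lattice
\begin{equation*}
    \Lambda_n=\left\{(x,y)=\left(q/Q,\ Q^{1/d}(qn\alpha-\ba)\right):q\in\Z,\ \ba\in\Z^d\right\}\subset\R\times\R^d.
\end{equation*}
The hypothesis $f_\alpha(Q)\geq\eps$ implies that
\begin{equation}\label{eq:empty_box}
    \Lambda_n\cap\{|x|\leq1,\ |y|<\eps\}=\{0\}\qquad\text{for all }n\leq Q.
\end{equation}
In particular, for $n\leq Q$ every unit cube contains $O(1)$ points of $\Lambda_n$. For $c\in\N$ let $\sigma_c(x,y)=(cx,y)$. Moving a factor $c$ from $q$ to $n$ shows that
\begin{equation}\label{eq:transfer}
    \{(x,y)\in\Lambda_n:c\mid q\}=\sigma_c\Lambda_{cn}.
\end{equation}
This transfer is classical. It yields the inequality of Lagarias and Shallit \cite{LS} between the Lagrange constants of a number and of its multiples. Erazo and Moreira \cite{EM} use it, treating separately the denominators divisible by $c$ and those coprime to $c$, to find all values of the ratio of these constants.

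We shall average over $n$ with a weight that is almost unchanged when $n$ is multiplied by a small integer. Let
\begin{equation*}
    P=\sqrt{\log Q},\qquad r=\#\{p\leq P\},\qquad s=\frac{10\,r}{9\log Q}.
\end{equation*}
By Chebyshev's estimates, $r\asymp P/\log P$ and $s\log P\ll1/P$. Let $\cS$ be the set of $P$-smooth positive integers, with the probability measure
\begin{equation*}
    w(n)=n^{-s}\prod_{p\leq P}(1-p^{-s}).
\end{equation*}
Under $w$ the valuations $v_p(n)$, for $p\leq P$, are independent geometric variables. The variable $v_p(n)\log p$ has mean $(1+O(1/P))/s$ and variance at most $1/s^2$. So $\log n$ has mean $(0.9+o(1))\log Q$ and variance $O((\log Q)^2/r)$, and therefore
\begin{equation}\label{eq:size}
    w\left(\left\{n\in\cS:n\notin[Q^{0.8},Q^{0.95}]\right\}\right)\ll1/r.
\end{equation}

Write $\mathbb{E}F(n)=\sum_{n\in\cS,\,n\leq Q}w(n)F(n)$. Let $c\leq P$, and let $F\geq0$ satisfy $F(n)\leq C$ and $F(cn)\leq C$ for all $n\leq Q$. Then
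\begin{equation}\label{eq:invariance}
    \mathbb{E}F(cn)=\mathbb{E}F(n)+O(C/r).
\end{equation}
Indeed, the terms with $n>Q/c$ contribute $O(C/r)$ to the left side, by \eqref{eq:size}. The other terms add up to $c^s\sum w(m)F(m)$, summed over the multiples $m\leq Q$ of $c$ in $\cS$. Finally, $c^s=1+O(1/r)$, and the elements of $\cS$ not divisible by $c$ have total weight $1-c^{-s}\ll1/r$.

The first step is to show that, on average, the lattices $\Lambda_n$ have few points near the hyperplane $x=0$.

\begin{lemma}\label{lem:vertical}
For fixed $Y\geq1$ and $B\geq4$ we have
\begin{equation*}
    \limsup_{Q\to\infty}\ \mathbb{E}\,\#\{(x,y)\in\Lambda_n:0<x\leq1/B,\ |y|\leq Y\}\ll Y^d\,\frac{\log B}{B}.
\end{equation*}
\end{lemma}

\begin{proof}
Call a pair $(q,n)\in\N\times\cS$ \emph{close} if $n\leq Q$ and $\norm{qn\alpha}\leq YQ^{-1/d}$, and give it the weight $w(n)$. For large $Q$, a close pair corresponds to exactly one point $(q/Q,y)\in\Lambda_n$ with $|y|\leq Y$. For any $B\geq1$, let $V(B)$ be the total weight of the close pairs with $q\leq Q/B$. This is the quantity to be bounded. We claim that, uniformly in $B\geq1$,
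\begin{equation}\label{eq:packing1}
    \sum_{\substack{(q,n)\text{ close}\\ q\leq Q/B}}\ \sum_{\substack{b\in\cS,\ b\leq B\\ \gcd(b,q)=1}}w(nb)\ll Y^d.
\end{equation}

Since $w$ is a probability measure, it suffices to show that each value of $nb$ comes from $O(Y^d)$ terms. Take two terms $(q,n,b)$ and $(q',n',b')$ with $nb=n'b'$, and suppose that their points satisfy $|y-y'|<\eps$. Put $m=\gcd(n,n')$. Then $n/m$ divides $b'$ and $n'/m$ divides $b$, so $qn/m$ and $q'n'/m$ are integers in $[1,Q]$. Thus $\Lambda_m$ contains the point
\begin{equation*}
    \left(\frac{qn-q'n'}{mQ},\ y-y'\right),
\end{equation*}
which must vanish by \eqref{eq:empty_box}. Dividing $qn=q'n'$ by $nb=n'b'$ gives $q/b=q'/b'$. Both fractions are reduced, so the two terms coincide. As $[-Y,Y]^d$ is a union of $O(Y^d)$ sets of diameter less than $\eps$, this proves \eqref{eq:packing1}.

Next let $B\geq4$ and $B'=\min\{B,P\}$. Restrict \eqref{eq:packing1} to the primes $b$ in $(B'/2,B']$, for which $w(nb)\gg w(n)$. For one of these primes $p$, the close pairs with $q\leq Q/B$ and $p\nmid q$ have total weight $O(Y^d\log B'/B')$. By \eqref{eq:transfer} and \eqref{eq:invariance}, those with $p\mid q$ have total weight $V(pB)+O(Y^d/r)$. Since $1/r\ll\log B'/B'$, we get
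\begin{equation*}
    V(B)\leq V(BB'/2)+O\left(Y^d\,\frac{\log B'}{B'}\right).
\end{equation*}
Iterate this until the argument is at least $P^2$. The argument at least doubles in each step, and at most two steps start in $[P,P^2)$. Hence
\begin{equation}\label{eq:iteration}
    V(B)\leq V(P^2)+O\left(Y^d\,\frac{\log B}{B}\right)\qquad\text{for }4\leq B\leq P.
\end{equation}

It remains to show that $V(P^2)\to0$. Let $(q,n)$ be a close pair with $q\leq Q/P^2$ and $n\leq Q^{0.95}$. At least $r/2$ primes $p\leq P$ satisfy $p^{v}\leq Q^{2/r}$, where $v=v_p(q)$. For each of them put
\begin{equation*}
    q'=q/p^v,\qquad n'=np^v,\qquad b=p^{\lfloor v/2\rfloor+1}.
\end{equation*}
The pair $(q',n')$ is close and $\gcd(b,q')=1$. Also $q'\leq Q/b^2$, because $b^2\leq P^2p^v$. There is a number $B=2^{2^i}$, with $i\geq0$ an integer, such that $b\leq B\leq b^2\leq Q$. The triple $(q',n',b)$ occurs in \eqref{eq:packing1} for this $B$, and
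\begin{equation*}
    w(n'b)\geq(PQ^{3/r})^{-s}w(n)\gg w(n).
\end{equation*}
The map $(q,n,p)\mapsto(q',n',b)$ is at most two-to-one, and there are $O(\log\log Q)$ values of $i$. Summing \eqref{eq:packing1} over $i$, and using \eqref{eq:size} for the pairs with $n>Q^{0.95}$, we conclude that
\begin{equation*}
    V(P^2)\ll Y^d\,\frac{\log\log Q}{r}\longrightarrow0.\qedhere
\end{equation*}
\end{proof}

In contrast, Poisson summation forces a positive proportion of the lattices to have a nonzero point very near the line $y=0$.

\begin{lemma}\label{lem:horizontal}
After passing to a subsequence, there is $X\geq2$ such that, for every fixed $B\geq1$,
\begin{equation*}
    \liminf_{Q\to\infty}\ \mathbb{E}\,\#\{(x,y)\in\Lambda_n:0<x\leq X,\ |y|\leq1/B\}\geq\frac12.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\rho_Q$ be the average under $\mathbb{E}$ of the counting measure of $\Lambda_n\cap\{x>0\}$. It gives mass $O(1)$ to every unit cube. We may therefore assume that $\rho_Q$ converges vaguely on $\R^{d+1}$ to a measure $\rho$ with the same property. The integrals of rapidly decreasing continuous functions then converge as well. By Lemma~\ref{lem:vertical},
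\begin{equation}\label{eq:near_zero}
    \rho(\{|x|<1/B,\ |y|<Y\})\ll Y^d\,\frac{\log B}{B}\qquad(B\geq4,\ Y\geq1).
\end{equation}
In particular, $\rho$ is concentrated on $\{x>0\}$.

We begin by sieving $\rho$. By \eqref{eq:transfer} and \eqref{eq:invariance}, for fixed $c$ the part of $\rho_Q$ coming from the points with $c\mid q$ converges to the push-forward $\sigma_c\rho$. By inclusion--exclusion,
\begin{equation*}
    \nu_z:=\prod_{p\leq z}(1-\sigma_p)\,\rho
\end{equation*}
is the limit of the part of $\rho_Q$ in which $q$ has no prime factor up to $z$. So the measures $\nu_z$ are nonnegative, and as $z\to\infty$ they decrease to a measure $\nu\leq\rho$. For $j\in\N$ we have
\begin{equation*}
    \prod_{p\leq z}(1+\sigma_p+\dots+\sigma_{p^{j-1}})\,\nu_z=\prod_{p\leq z}(1-\sigma_{p^j})\,\rho.
\end{equation*}
By \eqref{eq:near_zero}, the mass that $\sigma_c\rho$ gives to a bounded set tends to $0$ as $c\to\infty$. Letting $j\to\infty$, we find that $\rho$ is the sum of $\sigma_c\nu_z$ over all $z$-smooth $c$. Consequently
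\begin{equation}\label{eq:decomposition}
    \rho=\sum_{c=1}^\infty\sigma_c\nu+\tau,\qquad\text{where}\quad\tau=\lim_{z\to\infty}\ \sum_{c\ z\text{-smooth}}\sigma_c(\nu_z-\nu)\geq0,
\end{equation}
and the limit is decreasing.

Next we show that $\tau$ scales like Lebesgue measure under $x\mapsto2x$. Let $g\geq0$ be a Schwartz function on $\R^d$, and for $t>0$ put
\begin{equation*}
    G(t)=\int_{\{x\leq t\}}g(y)\,d\tau=\lim_{z\to\infty}\int\Psi(t/x,z)\,g(y)\,d(\nu_z-\nu).
\end{equation*}
For fixed $x_0>0$, the range $x\geq x_0$ contributes at most
\begin{equation*}
    \frac{t}{x_0}\int_{\{x\leq t\}}g(y)\,d(\nu_z-\nu)
\end{equation*}
to the last integral, and this tends to $0$ as $z\to\infty$. On the range $x<x_0$ we use Lemma~\ref{lem:smooth} and the Cauchy--Schwarz inequality. Letting $z\to\infty$ and then $x_0\to0$, we obtain
\begin{equation*}
    G(2t)^2\leq G(t)\,G(4t).
\end{equation*}
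Fix $t$ and set $G_j=2^{-j}G(2^jt)$ for $j\in\Z$. Then $G_j^2\leq G_{j-1}G_{j+1}$. Since $\tau\leq\rho$, the bound on unit cubes and \eqref{eq:near_zero} give $G_j\ll_{g,t}1+|j|$. If one $G_j$ vanishes, then all of them do. Otherwise the ratios $G_{j+1}/G_j$ are nondecreasing, and a ratio different from $1$ would make $G_j$ grow exponentially in one direction. In both cases the sequence is constant, so
\begin{equation}\label{eq:doubling}
    G(2t)=2G(t)\qquad\text{for all }t>0.
\end{equation}

We now choose a test function that does not see $\tau$. Let
\begin{equation*}
    \Phi(x)=e^{-|x|}-2e^{-2|x|}.
\end{equation*}
It satisfies $\Phi(0)=-1$, $\widehat\Phi(0)=0$ and $|\widehat\Phi(t)|\ll(1+t^2)^{-1}$. For $x>0$,
\begin{equation*}
    \sum_{c=1}^\infty\Phi(cx)=\frac1{e^x-1}-\frac2{e^{2x}-1}=\frac1{e^x+1}.
\end{equation*}
Let $R\geq1$. By \eqref{eq:doubling} we have $\int\Phi(x/R)g(y)\,d\tau=0$. Thus \eqref{eq:decomposition} yields
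\begin{equation}\label{eq:positive}
    \int\Phi(x/R)\,g(y)\,d\rho=\int\frac{g(y)}{e^{x/R}+1}\,d\nu.
\end{equation}
The sum over $c$ may be interchanged with the integral because $\sum_c\sigma_c\nu\leq\rho$.

The left side of \eqref{eq:positive} can be computed by Poisson summation. By \eqref{eq:empty_box} and Mahler's compactness criterion, there is $\kappa=\kappa(d,\eps)>0$ such that, for $n\leq Q$, the dual lattice $\Lambda_n^*$ has no nonzero point of norm at most $\kappa$. Suppose from now on that $g$ is even and that $\widehat g$ is supported in $[-\kappa/2,\kappa/2]^d$. Distinct points $(x^*,y^*)\in\Lambda_n^*$ with $|y^*|\leq\kappa/2$ have first coordinates more than $\kappa$ apart. Hence
\begin{equation*}
    \sum_{(x,y)\in\Lambda_n}\Phi(x/R)\,g(y)=\sum_{(x^*,y^*)\in\Lambda_n^*\setminus\{0\}}R\,\widehat\Phi(Rx^*)\,\widehat g(y^*)=O_g(1/R).
\end{equation*}
On the left, the origin contributes $-g(0)$. The other points with $x=0$ have $y\in Q^{1/d}\Z^d$, and their contribution tends to $0$ as $Q\to\infty$. The points with $x<0$ contribute as much as those with $x>0$. Averaging over $n$, letting $Q\to\infty$ and using \eqref{eq:positive}, we get
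\begin{equation*}
    2\int\frac{g(y)}{e^{x/R}+1}\,d\nu=g(0)+O_g(1/R).
\end{equation*}
By monotone convergence as $R\to\infty$,
\begin{equation}\label{eq:mass}
    \int g(y)\,d\nu=g(0).
\end{equation}

Take a real, even, nonzero Schwartz function whose Fourier transform is supported in $[-\kappa/4,\kappa/4]^d$. Let $g_1$ be the convolution of its square with a centered Gaussian. Then $g_1>0$ everywhere, and \eqref{eq:mass} applies both to $g_1$ and to $(y_1^2+\dots+y_d^2)g_1(y)$. The second choice shows that $\nu$ is concentrated on $\{y=0\}$, and the first then shows that $\nu$ has total mass $1$. Since $\rho\geq\nu$, there is $X\geq2$ with $\rho((0,X)\times\{0\})\geq1/2$. The lemma follows from vague convergence, applied to the open set $\{0<x<X,\ |y|<1/B\}$.
\end{proof}

The last step turns these points into one very good rational approximation to $\alpha$. For $\ba\in\Z^d\setminus\{0\}$, the symbols $v_p(\ba)$, $p\mid\ba$ and $\gcd(q,\ba)$ refer to the greatest common divisor of the coordinates of $\ba$.

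\begin{proof}[Proof of Proposition \ref{prop:main}]
Take $X$ from Lemma~\ref{lem:horizontal} and put $K=3X/\eps$. Implied constants may now depend on $X$. For $B\geq K$, call a triple $(n,q,\ba)\in\cS\times\N\times\Z^d$ \emph{$B$-flat} if
\begin{equation*}
    n\leq Q^{0.95},\qquad q\leq XQ,\qquad\gcd(q,\ba)=1,\qquad\abs{qn\alpha-\ba}\leq B^{-1}Q^{-1/d}.
\end{equation*}
Give it the weight $w(n)$, and let $H(B)$ be the total weight of the $B$-flat triples. Each $n$ occurs in $O(1)$ of them.

By \eqref{eq:empty_box}, a flat triple has $q>Q$, and hence $\ba\neq0$. Moreover, the largest $P$-smooth divisor of $q$ is less than $X$. Otherwise $q$ would have a divisor $c\in[X,XP]$, and the factorization $qn=(q/c)(cn)$ would contradict $f_\alpha(Q)\geq\eps$.

For $n\leq Q^{0.95}$, every point counted in Lemma~\ref{lem:horizontal} is a positive multiple of the point given by a $B$-flat triple. Since $q>Q$, each triple accounts for at most $X$ such multiples. With \eqref{eq:size}, this gives
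\begin{equation}\label{eq:H_fixed}
    \liminf_{Q\to\infty}H(B)\geq\frac1{2X}\qquad\text{for every fixed }B\geq K.
\end{equation}

We claim that the following analogue of \eqref{eq:packing1} holds uniformly in $B\geq K$:
\begin{equation}\label{eq:packing2}
    \sum_{(n,q,\ba)\ B\text{-flat}}\ \sum_{\substack{b\mid n,\ b\leq B/K\\ \gcd(b,\ba)=1}}w(n)\ll1.
\end{equation}
As $w(n)\leq w(n/b)$, it suffices to show that each value $m=n/b$ comes from at most $X$ terms. For such a term, $(bq,\ba)$ defines a primitive point $(x,y)$ of $\Lambda_m$ with $1<x\leq BX/K$ and $|y|\leq1/B$. Let $(x_1,y_1)$ and $(x_2,y_2)$ be two such points, with $x_1\leq x_2$. By Dirichlet's theorem there are integers $1\leq i_1\leq x_2$ and $0\leq i_2\leq i_1$ such that $|i_1x_1-i_2x_2|\leq1$. We also have $|i_1y_1-i_2y_2|\leq2X/K<\eps$. By \eqref{eq:empty_box} the two points are proportional, and being primitive they are equal. So $m$ determines $\ba$ and $bq$. Since $b$ is $P$-smooth, $m$ also determines the part of $q$ composed of primes larger than $P$. The remaining part of $q$ is less than $X$, and \eqref{eq:packing2} follows.

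Let $B\geq4K$ and $B'=\min\{B/K,P\}$. By \eqref{eq:packing2}, there is a prime $p\in(B'/2,B']$ for which the $B$-flat triples with $p\mid n$ and $p\nmid\ba$ have total weight $O(\log B'/B')$. Those with $p\nmid n$ have total weight $O(1-p^{-s})=O(1/P)$. For each of the others, $(n/p,q,\ba/p)$ is a $pB$-flat triple of larger weight. Therefore
\begin{equation*}
    H(B)\leq H(BB'/2)+O\left(\frac{\log B'}{B'}\right).
\end{equation*}
Iterating as in \eqref{eq:iteration}, we obtain $H(B)\leq H(KP^2)+O(\log B/B)$ for $4K\leq B\leq KP$. Fix a sufficiently large $B$. By \eqref{eq:H_fixed}, for all large $Q$,
\begin{equation}\label{eq:H_deep}
    H(KP^2)\geq\frac1{4X}.
\end{equation}

Put $Z=r^{2/s}$, so that $\log Z\asymp(\log r)(\log Q)/r$. The integers $n\in\cS$ with $p^{v_p(n)}>Z$ for some $p$ have total weight at most $rZ^{-s}=1/r$. Let $\mathcal F$ be the set of $KP^2$-flat triples such that $n\geq Q^{0.8}$ and $p^{v_p(n)}\leq Z$ for all $p$. By \eqref{eq:size} and \eqref{eq:H_deep}, its total weight is at least $1/(5X)$.

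For $(n,q,\ba)\in\mathcal F$ set $k=n/\gcd(n,\ba)$. The point $\xi=\ba/(qn)$ has denominator $qk\leq XQk$, and
\begin{equation*}
    \abs{\alpha-\xi}\leq\frac{Q^{-1/d}}{qn}\leq Q^{-9/5-1/d}.
\end{equation*}
So the proof is complete if $k\leq Q^{\gamma/2}$ for some triple in $\mathcal F$. Suppose that $k>Q^{\gamma/2}$ for all of them.

Fix a triple in $\mathcal F$. The primes with $p^{v_p(k)}<Q^{\gamma/(4r)}$ contribute a factor at most $Q^{\gamma/4}$ to $k$, and every other prime contributes a factor at most $Z$. Hence the number of primes with $p^{v_p(k)}\geq Q^{\gamma/(4r)}$ is at least
\begin{equation*}
    \frac{\gamma\log Q}{4\log Z}\gg\frac{r}{\log r}.
\end{equation*}
Let $p$ be one of them and let $v=v_p(\ba)$, so that $v_p(n)=v+v_p(k)$. With $\ell=\lceil(\log r)^2\rceil$, put
\begin{equation*}
    n'=n/p^v,\qquad\ba'=\ba/p^v,\qquad b=p^{\lfloor v/\ell\rfloor+1}.
\end{equation*}
For large $Q$ we have $b\leq PZ^{1/\ell}\leq Q^{\gamma/(4r)}$, so $b$ divides $n'$. Also $\gcd(b,\ba')=1$ and $b^2\leq P^2p^v$, and the triple $(n',q,\ba')$ is $KP^2p^v$-flat. Choose $i\geq0$ with $b\leq2^{2^i}\leq b^2$. Then $(n',q,\ba')$ and $b$ occur in \eqref{eq:packing2} for $B=K2^{2^i}$, and $w(n')\geq w(n)$.

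The map $(n,q,\ba,p)\mapsto(n',q,\ba',b)$ is at most $\ell$-to-one, and there are $O(\log\log Q)$ values of $i$. Summing \eqref{eq:packing2} over $i$ gives
\begin{equation*}
    \frac1{5X}\cdot\frac{r}{\log r}\ll(\log r)^2\log\log Q.
\end{equation*}
This is false for large $Q$, because $r\asymp\sqrt{\log Q}/\log\log Q$. The contradiction proves the proposition.
\end{proof}

We close by computing the dimension of the set $E$ of real numbers with $f_\alpha(Q)\not\to0$. Let $\mathcal Q\subset\N$ be a set whose sum of reciprocals diverges, and let $\mu>2$. By a theorem of Borosh and Fraenkel \cite{BF}, the numbers $\alpha$ such that $\norm{q\alpha}<q^{1-\mu}$ for infinitely many $q\in\mathcal Q$ form a set of Hausdorff dimension $2/\mu$. By Corollary~\ref{cor:criterion}, the set $E$ contains the irrational elements of this set when $\mathcal Q$ is the set of primes and $\mu=3$. It is contained in this set when $\mathcal Q=\N$ and $2<\mu<3$. Hence $\dim_HE=2/3$.

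\end{document}
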